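# Christoffel functions without the Szegő condition: a local law on the absolutely continuous spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\mu=w\,dx+d\mu_s$ be any measure on the line that is determined by its moments. We prove that, for almost every $x$ with $w(x)>0$, the zeros of the $n$-th orthogonal polynomial have density asymptotic to $w(x)K_n(x,x)$ near $x$ on every scale between the microscopic and the macroscopic. The same holds on the unit circle and for Schrödinger operators. It follows that $K_n(x,x)=O(n)$ at these points, and that $w(x)K_n(x,x)/n$ converges to the density of states whenever the latter exists. This removes the Szegő condition from the theorems of Máté–Nevai–Totik and Totik, and ergodicity from the theorem of Avila–Last–Simon. We also show that the differential Chebyshev–Markov–Stieltjes limit of Gilboa and Peled holds almost everywhere for every measure with infinite support in an interval.

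## 1. Introduction

Let $d\mu=w\,dx+d\mu_s$ be a probability measure on $\mathbb R$, with $\mu_s$ singular and orthonormal polynomials $p_n(x)=\gamma_nx^n+\cdots$. Put
$$\Sigma=\{w>0\},\qquad K_n(z,\xi)=\sum_{j<n}p_j(z)\overline{p_j(\xi)}.$$
The Christoffel function is
$$\lambda_n(x)=\frac1{K_n(x,x)}=\min\Big\{\int|P|^2d\mu:\ \deg P<n,\ P(x)=1\Big\}.$$
It governs the error in the Chebyshev–Markov–Stieltjes inequalities, so it measures how well finitely many moments determine $\mu$ near $x$. Throughout, "a.e." refers to Lebesgue measure.

### Previous results

Suppose that the normalized zero counting measures of $p_n$ converge to a measure $\nu$, the *density of states*. One expects that
$$\frac1n\,w(x)K_n(x,x)\longrightarrow\nu'(x)\qquad\text{for a.e. }x\in\Sigma. \tag{1.1}$$
This expectation is formulated in [ALS, (1.19)]. The main example is a *regular* measure, meaning one with compact support $E$ and $\gamma_n^{1/n}\to1/\operatorname{cap}E$. If $\operatorname{cap}E>0$, then $\nu$ is the equilibrium measure $\omega_E$ [ST, §3.1]. The best general results known to me are the following.

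* Máté, Nevai and Totik [MNT] proved (1.1) for the Szegő class on the circle. They also proved it for regular measures on $[-1,1]$, on subintervals where $\log w$ is integrable. Totik [T] treated general compact supports and Findley [F] gave the local version on the circle, under the same local Szegő condition.
* Avila, Last and Simon [ALS] proved (1.1) for almost every member of an ergodic family of Jacobi matrices.
* For general measures, Fatou's lemma gives $\liminf K_n(x,x)/n<\infty$ a.e. on $\Sigma$; see Last and Simon [LS]. The individual terms $p_j(x)$ can be unbounded on a subset of $\Sigma$ of positive measure, by Avila's disproof of the Schrödinger conjecture [Av].
* Eichinger, Lukić and Simanek [ELS] proved sine kernel universality a.e. on $\Sigma$ for every determinate measure, at the implicit scale $1/K_n(x,x)$. Their theorem does not determine this scale.

The recent papers [BN, §1] and [ELY, §1] describe the same state of knowledge about (1.1). We prove (1.1) with no further hypothesis, using [ELS] as an input.

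### Results

We treat three settings together. In each, $w$ is the density of the absolutely continuous part of $\mu$ with respect to $dx$, and $\Sigma=\{w>0\}$.

**(R)** $\mu$ is a probability measure on $\mathbb R$ with infinite support and finite moments, and it is determined by its moments. Determinacy is automatic for compact support. $N_n$ is the counting measure of the zeros of $p_n$.

**(T)** $\mu$ is a probability measure on the unit circle with infinite support, viewed as a $2\pi$-periodic measure on $\mathbb R$. Its orthonormal polynomials are $\varphi_j(\zeta)=\gamma_j\zeta^j+\cdots$, and $K_n(x,x)=1/\lambda_n(x)=\sum_{j<n}|\varphi_j(e^{ix})|^2$. The measure $N_n$ counts the real $t$ for which $e^{it}$ is a zero of the paraorthogonal polynomial $\Pi_n(\zeta)=\varphi^*_{n-1}(\zeta)-\zeta\varphi_{n-1}(\zeta)$.

**(S)** $\mu$ is the spectral measure of $-d^2/ds^2+V$ on $[0,\infty)$, with a self-adjoint boundary condition at $0$. Here $V\in L^1_{\rm loc}[0,\infty)$ is real and limit point at infinity. Let $\phi(s,z)$ be the standard normalized solution satisfying the boundary condition, and for real $n>0$ put $K_n(z,\xi)=\int_0^n\phi(s,z)\overline{\phi(s,\xi)}\,ds$. The measure $N_n$ counts the eigenvalues on $[0,n]$ with a Dirichlet condition at $n$.

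**Theorem 1 (local law).** *In each setting the following holds for a.e. $x\in\Sigma$. Put $\kappa_n=w(x)K_n(x,x)$. Then $\kappa_n\to\infty$, and for every $\varepsilon>0$ there are $r_0,T>0$ such that*
$$\left|\frac{N_n(I)}{\kappa_n|I|}-1\right|\le\varepsilon$$
*for all $n$ and all intervals $I\ni x$ with $T/\kappa_n\le|I|\le r_0$.*

The essential point is that $r_0$ does not depend on $n$.

**Theorem 2.** *At every point $x$ where Theorem 1 holds:*

*(a) $K_n(x,x)=O(n)$ in settings (R) and (T), and in (S) if $V$ is bounded below.*

*(b) Suppose that $n_j\to\infty$, $c_j>0$, and $N_{n_j}/c_j$ converges vaguely to a locally finite measure $\nu$. Then $\nu'(x)=\lim_{r\to0}\nu([x-r,x+r])/2r$ exists, and*
$$w(x)K_{n_j}(x,x)/c_j\to\nu'(x).$$

*In particular, (1.1) holds whenever the density of states exists.*

For the classical formulas we obtain a necessary and sufficient condition.

**Theorem 3.** *Assume $|\Sigma|>0$.*

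*(a) If $\mu$ is regular with compact support $E\subset\mathbb R$, then $n\lambda_n(x)\to w(x)/\omega_E'(x)$ for a.e. $x\in\Sigma$.*

*(b) If $\operatorname{supp}\mu\subset[-1,1]$, then $n\lambda_n(x)\to\pi\sqrt{1-x^2}\,w(x)$ a.e. on $[-1,1]$ if and only if $\gamma_n^{1/n}\to2$.*

*(c) On the circle, $n\lambda_n(x)\to2\pi w(x)$ a.e. if and only if $\gamma_n^{1/n}\to1$.*

By the Erdős–Turán criterion, the conditions in (b) and (c) hold whenever $w>0$ a.e. on the interval or circle, even if $\log w$ is integrable on no subinterval. In (a), the set $E$ may be a Cantor set.

**Corollary 4.**

*(a) (Averaged Schrödinger conjecture.) In (R), for a.e. $x\in\Sigma$, every solution $u$ of the three-term recurrence at $x$ satisfies $\sum_{j<n}|u_j|^2=O(n)$. In (S) with $V$ bounded below, for a.e. $x\in\Sigma$, every solution of $-u''+Vu=xu$ satisfies $\int_0^n|u|^2=O(n)$.*

*(b) (Strong clock behavior.) Let $\mu$ have compact support in $\mathbb R$ and a density of states $\nu$. Number the zeros $x_j^{(n)}$ of $p_n$ in increasing order, with $x^{(n)}_{-1}<x\le x^{(n)}_0$. For a.e. $x\in\Sigma$ we have $\nu'(x)>0$ and $n(x^{(n)}_{j+1}-x^{(n)}_j)\to1/\nu'(x)$ for every $j\in\mathbb Z$.*

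*(c) (Fejér–Lebesgue theorem.) Let $\mu$ have compact support in $\mathbb R$, let $g\in L^2(\mu)$, and put $S_kg(x)=\int g(t)K_k(t,x)\,d\mu(t)$. Then $\frac1n\sum_{k=1}^n|S_kg(x)-g(x)|\to0$ for a.e. $x\in\Sigma$.*

Finally, for $\mu$ on $[-1,1]$ define
$$M_n^+(x)=\sup_\sigma\sigma([-1,x]),\qquad M_n^-(x)=\inf_\sigma\sigma([-1,x)),$$
where $\sigma$ ranges over positive measures on $[-1,1]$ with the same moments as $\mu$ up to order $2n-1$. Gilboa and Peled [GP] proved estimates that give $(M_n^\pm)'\to w$ when $d\mu=w\,dx$ with $w$ piecewise absolutely continuous and bounded away from zero. They asked in what generality such a differential version of the Chebyshev–Markov–Stieltjes inequalities holds.

**Theorem 5.** *For every probability measure $\mu$ on $[-1,1]$ with infinite support,*
$$(M_n^\pm)'(x)\to w(x)\ \text{ for a.e. }x\in(-1,1),\qquad \frac{M_n^+(x)-M_n^-(x)}{\lambda_n(x)}\to1\ \text{ for a.e. }x\in\Sigma.$$

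Unlike the estimates of [GP] for Lipschitz and Sobolev weights, our results give no rate of convergence.

### Method

Consider $Q(z)=\pi w(x)(z-x)K_n(z,x)$. By [ELS], it looks like $\sin\pi\kappa_n(z-x)$ at distance of order $1/\kappa_n$ from $x$. Its exponential growth rate can change from one scale to another only through the values of $\log|Q|$ near the real axis.

The Szegő condition is the traditional way to control these values. We use instead the Green function $G$ of the complement of a compact set of density points of $\{w\ge1/k\}$. This works because $\int G(t)(t-x)^{-2}dt<\infty$ at almost every point $x$ of that set. The barrier argument in Section 3 is in the spirit of Benedicks's work on Denjoy domains [Be].

## 2. Four known properties

In each setting there is a Weyl function $m$, analytic in $\mathbb C_+$, whose imaginary part is positive and has nontangential limit $\pi w(x)$ a.e. We use only the following facts about $K_n$.

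**(A1) Christoffel–Darboux formula.** There are real entire functions $A_n,B_n$ of at most exponential type such that
$$K_n(z,\xi)=\frac{B_n(z)A_n(\bar\xi)-A_n(z)B_n(\bar\xi)}{z-\bar\xi}.$$
Moreover $K_n(z,z)>0$ on $\mathbb C$, and $N_n$ counts the zeros of $B_n$.

**(A2) Reproducing identity.** For real $x$, $\int K_n(t,x)^2d\mu(t)=K_n(x,x)$.

**(A3) Weyl circles.** For each $n\ge2$ there is a family $\mathcal F_n$ of analytic functions on $\mathbb C_+$ with nonnegative imaginary part. Their values at any $z\in\mathbb C_+$ fill a circle of diameter
$$\Delta_n(z)=\frac1{\operatorname{Im}z\;K_n(z,z)},$$
and $m(z)$ lies inside or on this circle.

**(A4) Universality** ([ELS, Theorem 1.2] and its Schrödinger and unit circle versions in §1 there). Suppose that $\operatorname{Im}m$ has nontangential limit $\pi w(x)\in(0,\infty)$ at $x$. Then, locally uniformly on $\mathbb C^2$,
$$\frac{K_n(x+\zeta/\kappa_n,\;x+\zeta'/\kappa_n)}{K_n(x,x)}\longrightarrow\frac{\sin\pi(\zeta-\bar\zeta')}{\pi(\zeta-\bar\zeta')}.$$
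At such a point $\mu(\{x\})=0$, so $\kappa_n$ increases to infinity.

In (R), take $B_n=p_n$ and $A_n=a_np_{n-1}$, where $a_n=\gamma_{n-1}/\gamma_n$. In (S), take $B_n=\phi(n,\cdot)$ and $A_n=\partial_s\phi(n,\cdot)$. Properties (A1)–(A3) are then classical; see [Ak, Chapters 1–2] and [CL, Chapter 9].

For (T) we give the normalization, using standard identities from [S, Chapters 2–3]. Let $k_n$ be the usual Christoffel–Darboux kernel on the circle, and put
$$K_n(z,\xi)=e^{-i(n-1)(z-\bar\xi)/2}\,k_n(e^{iz},e^{i\xi})\,\frac{\sin((z-\bar\xi)/2)}{(z-\bar\xi)/2}.$$
Then (A1) holds with
$$A_n-iB_n=\sqrt2\,e^{-inz/2}\varphi^*_{n-1}(e^{iz}),\qquad A_n+iB_n=\sqrt2\,e^{-inz/2}e^{iz}\varphi_{n-1}(e^{iz}).$$
Property (A2) follows from $\sum_{j\in\mathbb Z}\sin^2s/(s+\pi j)^2=1$. The last factor in $K_n$ tends to $1$ under the scaling in (A4).

For (A3), put $m(z)=\frac i2\mathsf F(e^{iz})$, where $\mathsf F$ is the Carathéodory function. With the second kind polynomials $\psi_j$ and the Schur iterates $f_j$,
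$$\mathsf F=\frac{\psi^*_{n-1}+\zeta f_{n-1}\psi_{n-1}}{\varphi^*_{n-1}-\zeta f_{n-1}\varphi_{n-1}}.$$
Replacing $f_{n-1}$ by unimodular constants gives Carathéodory functions. Since $\psi_j\varphi_j^*+\varphi_j\psi_j^*=2\zeta^j$, their values at $\zeta=e^{iz}$ fill a circle that encloses $\mathsf F(\zeta)$ and has radius
$$\frac{2|\zeta|^n}{(1-|\zeta|^2)k_n(\zeta,\zeta)}=\Delta_n(z).$$
Multiplying by $i/2$ gives (A3).

We use Harnack's inequality in the following form. If $h\ge0$ is harmonic in $\mathbb C_+$, then
$$h(z)\le\frac{|z-\bar\xi|^2}{\operatorname{Im}z\,\operatorname{Im}\xi}\,h(\xi),\qquad z,\xi\in\mathbb C_+. \tag{2.1}$$

## 3. An estimate for entire functions

For integers $k\ge1$ define
$$F_k=\Big\{t\in[-k,k]:\ \big|[t-r,t+r]\cap\{w\ge1/k\}\big|\ge r\ \text{ for all }0<r\le1/k\Big\}.$$
These sets are compact. By Lebesgue's density theorem they cover almost all of $\Sigma$. If $|F_k|>0$, let $\omega_k$ be the equilibrium measure of $F_k$, and let
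$$G_k(z)=\int\log|z-t|\,d\omega_k(t)-\log\operatorname{cap}F_k.$$
This function is nonnegative and subharmonic on $\mathbb C$, and positive and harmonic off $F_k$. By Frostman's theorem it vanishes quasi-everywhere, hence a.e., on $F_k$.

Call $x\in\Sigma$ **good** if it satisfies the hypothesis of (A4) and there is $k$ with
$$x\in F_k,\qquad|F_k|>0,\qquad G_k(x)=0,\qquad\sup_{r>0}\frac{\omega_k([x-r,x+r])}r<\infty.$$
The maximal function of a finite measure is finite a.e., so almost every $x\in\Sigma$ is good.

In Sections 3 and 4 we fix a good point, translate it to $0$, and write $F,\omega,G$ for $F_k,\omega_k,G_k$. Constants $c,C$ may depend on $\mu$ and on this point, but never on $n$. We write $D(t,r)$ for a closed disc.

**Lemma 6.**

*(a) $G(z)\le C|z|$ on $\mathbb C$, and $G(z)\ge c|\operatorname{Im}z|$ for $|z|\le1$.*

*(b) $\int_{\mathbb R}G(t)t^{-2}dt<\infty$.*

*(c) For $r,\delta>0$ we have $G(t+i\delta)\ge G(t)$ on $\mathbb R$, and*
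$$\int_{\mathbb R}\frac{r\,(G(t+i\delta)-G(t))}{t^2+r^2}\,dt\le C\delta.$$

*Proof.* Since $G(0)=0$, Jensen's formula shows that the mean of $G$ over $|z|=2r$ is $\int_0^{2r}\omega([-s,s])\,ds/s\le Cr$. As $G\ge0$ is subharmonic, its values on $|z|=r$ are at most three times this mean. The lower bound in (a) follows from (2.1) and $G(\bar z)=G(z)$.

For $\delta\ge0$,
$$\frac1\pi\int_{\mathbb R}\frac{r\,G(t+i\delta)}{t^2+r^2}\,dt=G(i(r+\delta)),$$
because the same identity holds for each function $\log|z-s|$ with $s\in\mathbb R$. Take $\delta=0$, divide by $r$ and let $r\downarrow0$. Part (a) and monotone convergence give (b).

The inequality $G(t+i\delta)\ge G(t)$ is clear from the definition. The rest of (c) follows from the identity above and from $\partial_yG(iy)=\int y(s^2+y^2)^{-1}d\omega(s)\le C$. ∎

The next lemma is a standard harmonic measure estimate.

**Lemma 7.** *There is an absolute constant $\alpha\in(0,1)$ with the following property. Let $t\in\mathbb R$, and let $u\ge0$ be continuous and subharmonic on $\mathbb C$. If $u$ vanishes on a subset of $[t-r,t+r]$ of measure at least $r/2$, then*
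$$\max_{D(t,r)}u\le2^{-\alpha}\max_{D(t,2r)}u.$$

*Proof.* We may assume $t=0$ and $r=1/2$. Let $Z$ be the zero set of $u$ in $[-1/2,1/2]$, and put
$$p(z)=\int_Z\log\left|\frac{1-sz}{z-s}\right|ds.$$
This function is continuous on the closed unit disc, harmonic off $Z$, and zero on the unit circle. It is bounded by an absolute constant $C_1$, and $p\ge\frac14\log\frac54$ on $D(0,1/2)$. The maximum principle gives $u\le(1-p/C_1)\max_{D(0,1)}u$, and the claim follows. ∎

Put $\beta=1-\alpha$. For $\kappa\ge1$ define
$$W_\kappa(z)=\kappa\big(G(z)+|z|^2\big)+(1+\kappa|z|)^\beta.$$
The following estimate replaces the Szegő condition.

**Proposition 8.** *For every $b\ge1$ there is $C$ such that the following holds. If $\kappa\ge1$ and $f$ is an entire function with*
$$|f(z)|\le e^{b(1+\kappa|z|)}\ \text{ on }\mathbb C,\qquad\int|f|^2d\mu\le b/\kappa,$$
*then $\log|f|\le CW_\kappa$ on $\mathbb C$.*

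*Proof.* Put $\delta=1/\kappa$, $R=1/k$ and $u=\log^+(|f|/\sqrt{kb})$. For $|z|\ge R$ the conclusion follows directly from the growth assumption. It therefore suffices to show that $u\le CW_\kappa$ for $|z|<R$.

*Step 1: a bound on $F$.* The set where $w\ge1/k$ and $|f|^2>kb$ has Lebesgue measure at most $\delta$. Hence, for $t\in F$ and $2\delta\le r\le R$, the function $u$ vanishes on a subset of $[t-r,t+r]$ of measure at least $r-\delta\ge r/2$.

Let $t\in F$ with $4\delta<|t|\le R$, and let $j$ be the largest integer with $2^{-j}|t|\ge2\delta$. Applying Lemma 7 with $r=2^{-1}|t|,\dots,2^{-j}|t|$ gives
$$u(t)\le2^{-j\alpha}\max_{D(t,|t|)}u\le(4\delta/|t|)^\alpha\,b\,(1+2\kappa|t|).$$
For $|t|\le4\delta$ we have $u(t)\le5b$. Thus
$$u(t)\le C_2\big(1+(\kappa|t|)^\beta\big),\qquad t\in F\cap[-R,R]. \tag{3.1}$$

*Step 2: a barrier.* By Lemma 6(a), choose $C_3$ with $C_3G(z)\ge2|\operatorname{Im}z|$ for $|z|\le1$. For $0<r\le R$ put
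$$V_r(z)=\frac{\operatorname{Re}(z^2)}{r^2}+\frac{C_3G(z)}r.$$
This function is harmonic off $F$, and $V_r(z)\ge|z|^2/r^2$ for $|z|\le r$. Define $h_r=\min(1,V_r)$ for $|z|<r$, and $h_r=1$ for $|z|\ge r$. Since $V_r\ge1$ on $|z|=r$, the function $h_r$ is continuous and superharmonic on $\mathbb C\setminus F$. By Lemma 6(a),
$$\min(1,|z|^2/r^2)\le h_r(z)\le\min(1,C|z|/r). \tag{3.2}$$
Therefore
$$H(z)=\beta\int_0^Rh_r(z)\,r^{\beta-1}dr$$
is continuous and superharmonic on $\mathbb C\setminus F$. Splitting the integral at $r=|z|$ and using $0<\beta<1$, we get
$$|z|^\beta\le H(z)\le C|z|^\beta,\qquad|z|\le R. \tag{3.3}$$

*Step 3: comparison.* Let
$$\Psi=b(1+\kappa)h_R+C_2(1+\kappa^\beta H).$$
Then $u-\Psi$ is subharmonic on $\{|z|<R\}\setminus F$, and its upper limit at every boundary point is at most $0$. On $|z|=R$ this follows from (3.2) and the growth assumption. On $F$ it follows from (3.1), (3.3) and the continuity of $u$.

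So $u\le\Psi$ on $\{|z|<R\}\setminus F$. On $F\cap(-R,R)$ this inequality holds by (3.1) and (3.3). Finally, for $|z|<R$ we have $h_R\le V_R\le C(G+|z|^2)$, so (3.3) gives $\Psi\le CW_\kappa$. ∎

## 4. Proof of Theorem 1

We prove the theorem at the good point $0$. Take $n$ large and drop it from the notation. Put $\kappa=\kappa_n\ge1$, $\delta=1/\kappa$, and
$$f(z)=\frac{K(z,0)}{K(0,0)},\qquad Q(z)=\pi\kappa zf(z)=\pi w(0)\big(A(0)B(z)-B(0)A(z)\big).$$
By (A4),
$$Q(\delta\zeta)\to\sin\pi\zeta\quad\text{locally uniformly as }n\to\infty. \tag{4.1}$$

By (A1), $A$ and $B$ have no common zero, and $B/A$ maps $\mathbb C_+$ into itself. So the zeros of $Q$ and of $B$ are real and simple, and they interlace or coincide. It therefore suffices to count the zeros of $Q$.

**Step 1: a lower bound.** We show that
$$|Q(z)|\ge c\,(1+\kappa|z|)^{-2},\qquad\operatorname{Im}z\ge\delta. \tag{4.2}$$

Choose a real linear combination $P$ of $A$ and $B$ such that
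$$Q(z)P(\bar\xi)-P(z)Q(\bar\xi)=(z-\bar\xi)K(z,\xi).$$
Then
$$h(z):=\frac{\operatorname{Im}z\;K(z,z)}{|Q(z)|^2}=-\operatorname{Im}\frac{P(z)}{Q(z)}$$
is positive and harmonic in $\mathbb C_+$, and $|Q|^{-2}=h\,\Delta_n$.

By (A4) and its hypothesis, the quantities $h(i\delta)$, $\Delta_n(i\delta)$ and $\operatorname{Im}m(i\delta)$ have finite limits as $n\to\infty$. By (A3), every $\tilde m\in\mathcal F_n$ satisfies
$$\operatorname{Im}\tilde m(i\delta)\le\operatorname{Im}m(i\delta)+\Delta_n(i\delta)\le C.$$
For $\operatorname{Im}z\ge\delta$, inequality (2.1) with $\xi=i\delta$ now bounds both $h(z)$ and $\operatorname{Im}\tilde m(z)$ by $C(1+\kappa|z|)^2$. The Weyl circle at $z$ lies in the closed upper half-plane, so its diameter $\Delta_n(z)$ is at most $\sup_{\tilde m}\operatorname{Im}\tilde m(z)$. This proves (4.2).

**Step 2: a crude upper bound.** Put
$$v(z)=\log|Q(z+i\delta)|,$$
which is harmonic for $\operatorname{Im}z>-\delta$. By (4.2), there is $C_4\ge0$ such that $v(z)+2\log|\kappa z+i|+C_4$ is nonnegative in $\mathbb C_+$. By (4.1), the value of this harmonic function at $i\delta$ is bounded. So (2.1) gives
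$$v(t+ir)\le C\kappa r\qquad\text{for }r\ge\delta,\ |t|\le r.$$

The function $Q$ is real entire, of at most exponential type, and has only real zeros. By Hadamard's factorization, $|Q(t+iy)|$ is nondecreasing in $|y|$. Hence
$$\max_{|z|\le r}|Q(z)|\le e^{C\kappa r},\qquad r\ge\delta. \tag{4.3}$$
Since $|f|\le|Q|$ for $|z|\ge\delta$, the maximum principle gives $|f(z)|\le e^{C(1+\kappa|z|)}$ on $\mathbb C$. For later use, we also note that (4.3) and the bound on $h$ give
$$K(iy,iy)\le Cy^{-1}(1+\kappa y)^2e^{C\kappa y},\qquad y\ge\delta. \tag{4.4}$$

**Step 3: a two-sided bound.** By (A2), $\int|f|^2d\mu=w(0)/\kappa$. So Proposition 8 applies to $f$, with $b$ independent of $n$. Combining it with (4.2) and $\log(1+s)\le C(1+s)^\beta$, we obtain
$$|v(z)|\le CW_\kappa(z+i\delta),\qquad\operatorname{Im}z\ge0. \tag{4.5}$$
In particular, $|v|\le C\kappa$ on the closed upper half of the unit disc.

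**Step 4: the growth rate does not depend on the scale.** Fix $\eta\in(0,1)$ and put
$$v_1(z)=\frac1\pi\int_{-\eta}^\eta\frac{\operatorname{Im}z}{|t-z|^2}\,v(t)\,dt,\qquad J(\eta)=\int_{-\eta}^\eta\Big(1+\frac{G(t)}{t^2}\Big)dt.$$
By Lemma 6(b), $J(\eta)\to0$ as $\eta\to0$.

The function $v-v_1$ is harmonic and bounded by $C\kappa$ in the upper half of $\{|z|<\eta\}$, and it tends to $0$ on $(-\eta,\eta)$. By Schwarz reflection it extends harmonically to the whole disc as an odd function of $\operatorname{Im}z$. So there is a real number $\tau=\tau(n,\eta)$ with
$$|v(z)-v_1(z)-\tau\kappa\operatorname{Im}z|\le C\kappa|z|^2/\eta^2,\qquad z\in\mathbb C_+,\ |z|\le\eta/2. \tag{4.6}$$

Let $X\subset\mathbb C_+$ be compact, let $\zeta\in X$, and let $r\ge\delta$. The Poisson kernel at $r\zeta$ is at most $C_X\,r/(t^2+r^2)$. By (4.5), for real $t$,
$$|v(t)|\le C\Big[\kappa\big(G(t)+t^2\big)+\kappa\big(G(t+i\delta)-G(t)\big)+(1+\kappa|t|)^\beta\Big].$$
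Integrate the three terms against $r/(t^2+r^2)$ over $[-\eta,\eta]$:

* the first gives at most $\kappa rJ(\eta)$;
* the second gives at most $C$, by Lemma 6(c);
* the third gives at most $C(\kappa r)^\beta$, since $\beta<1$ and $\kappa r\ge1$.

Together with (4.6), this yields
$$\left|\frac{v(r\zeta)}{\kappa r}-\tau(n,\eta)\operatorname{Im}\zeta\right|\le C_X\Big(J(\eta)+(\kappa r)^{-\alpha}+\frac r{\eta^2}\Big) \tag{4.7}$$
whenever $\zeta\in X$, $r\ge\delta$ and $r|\zeta|\le\eta/2$. The constant $C_X$ does not depend on $\eta$, $r$ or $n$.

To identify $\tau$, take $\zeta=i$ and $r=Y\delta$, with $Y\ge1$ fixed. By (4.1),
$$\frac{v(iY\delta)}Y\longrightarrow\frac{\log\sinh\pi(Y+1)}Y\qquad(n\to\infty).$$
Letting first $n\to\infty$ and then $Y\to\infty$ in (4.7) gives
$$\limsup_{n\to\infty}|\tau(n,\eta)-\pi|\le CJ(\eta). \tag{4.8}$$

**Step 5: counting zeros.** Take any sequences $n_j,r_j$ with $r_j\to0$ and $\kappa_{n_j}r_j\to\infty$. Then $n_j\to\infty$. Define the subharmonic functions
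$$U_j(\zeta)=\frac{\log|Q_{n_j}(r_j\zeta)|}{\kappa_{n_j}r_j}.$$
In (4.7), let $j\to\infty$, use (4.8), and then let $\eta\to0$. The shift by $i\delta$ in the definition of $v$ moves $\zeta$ by only $i/(\kappa_{n_j}r_j)\to0$. Using also $|Q(\bar z)|=|Q(z)|$, we conclude that
$$U_j(\zeta)\to\pi|\operatorname{Im}\zeta|\quad\text{locally uniformly on }\mathbb C\setminus\mathbb R.$$

By (4.3), the $U_j$ are locally uniformly bounded above on $\mathbb C$. The compactness theorem for subharmonic functions [H, Theorem 4.1.9] then gives convergence in $L^1_{\rm loc}(\mathbb C)$. So the Riesz measures converge vaguely:
$$\frac1{\kappa_{n_j}r_j}\sum_{Q_{n_j}(t)=0}\delta_{t/r_j}\longrightarrow\text{Lebesgue measure on }\mathbb R.$$
The limit has no atoms, so the convergence is uniform on intervals of length one that contain $0$. By interlacing, $N_{n_j}(I_j)/(\kappa_{n_j}r_j)\to1$ for any intervals $I_j\ni0$ of length $r_j$.

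If Theorem 1 failed at $0$ for some $\varepsilon$, taking $r_0=1/j$ and $T=j$ would produce sequences contradicting this limit. ∎

## 5. Asymptotics of Christoffel functions

### Proof of Theorem 2

Fix $\varepsilon\in(0,1)$ and $I=[x-r,x+r]$ with $2r\le r_0$. Since $\kappa_n\to\infty$, Theorem 1 gives, for all large $n$,
$$(1-\varepsilon)\kappa_n\le N_n(I)/2r\le(1+\varepsilon)\kappa_n. \tag{5.1}$$
In (R) and (T) we have $N_n(I)=O(n)$. The same holds in (S) when $V$ is bounded below, by Sturm comparison. This proves (a).

For (b), choose $r$ so that $x\pm r$ are not atoms of $\nu$. Then (5.1) gives
$$(1-\varepsilon)\limsup_j\frac{\kappa_{n_j}}{c_j}\le\frac{\nu([x-r,x+r])}{2r}\le(1+\varepsilon)\liminf_j\frac{\kappa_{n_j}}{c_j}.$$
By monotonicity of $r\mapsto\nu([x-r,x+r])$, this extends to all $r<r_0/2$. Since $\varepsilon$ is arbitrary, both limits in (b) exist, are finite, and are equal. ∎

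### Proof of Theorem 3

We recall the classical bound
$$\limsup_n n\lambda_n(x)\le Cw(x), \tag{5.2}$$
valid a.e. on the circle, or a.e. on the convex hull of a compact support in $\mathbb R$. It follows by testing with a polynomial that has modulus $1$ at $x$ and is bounded by $C/(1+n|t-x|)$. On the circle, use the normalized Dirichlet kernel. On the line, use $T_j(s)/(js)$, where $T_j$ is the Chebyshev polynomial, $j$ is the largest odd integer at most $n$, and $s=(t-x)/\operatorname{diam}(\operatorname{supp}\mu)$.

Thus $n\lambda_n\to0$ a.e. on $\{w=0\}$, and $\liminf\kappa_n/n>0$ a.e. on $\Sigma$.

Part (a) and the "if" part of (b) now follow from Theorem 2(b), since the zeros of a regular measure have the equilibrium distribution.

*The "only if" part of (b).* Choose a good point $x\in(-1,1)$ at which the limit holds. Take any subsequence along which $N_n/n\to\nu$ and $\gamma_n^{1/n}\to\gamma\in[2,\infty]$. It suffices to show that $\gamma=2$. Along the subsequence, for $z\in\mathbb C_+$,
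$$\tfrac1n\log|p_n(z)|\to U(z)=\log\gamma+\int\log|z-t|\,d\nu(t).$$
By (4.4) and Theorem 2(a), $U(x+iy)\le Cy$. In particular $\gamma<\infty$.

Let $g_0(z)=\log|z+\sqrt{z^2-1}|$ be the Green function of the complement of $[-1,1]$. For every measure on $[-1,1]$, one has $\liminf\frac1n\log|p_n|\ge g_0$ off that interval [ST, Theorem 1.1.4]. So $u=U-g_0$ is nonnegative and harmonic in $\mathbb C_+$, and $u(x+iy)\to0$ as $y\downarrow0$.

By Theorem 2(b), $\nu'(x)=1/(\pi\sqrt{1-x^2})$. Hence
$$\partial_yu(x+iy)\to\pi\nu'(x)-(1-x^2)^{-1/2}=0.$$
Thus $u(x+iy)=o(y)$, and (2.1) forces $u\equiv0$. Letting $z\to\infty$ gives $\gamma=2$.

*Part (c).* The polynomial $\Pi_n$ has $n$ zeros, all on the circle, and $\Pi_n(0)=\gamma_{n-1}$. For $|\zeta|<1$ we have the standard inequalities
$$|\varphi_{n-1}(\zeta)|\le|\varphi^*_{n-1}(\zeta)|,\qquad1-|\zeta|^2\le|\varphi^*_{n-1}(\zeta)|^2\le k_n(\zeta,\zeta).$$
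Therefore
$$(1-|\zeta|)^3\le|\Pi_n(\zeta)|^2\le4k_n(\zeta,\zeta). \tag{5.3}$$
Take any subsequence along which $N_n/n\to\nu$ and $\gamma_{n-1}^{1/n}\to\gamma\in[1,\infty]$. Along it, for $|\zeta|<1$,
$$\tfrac1n\log|\Pi_n(\zeta)|\to U(\zeta)=\log\gamma+\int_{[0,2\pi)}\log|1-\zeta e^{-it}|\,d\nu(t),$$
and $U\ge0$ by (5.3).

If $\gamma_n^{1/n}\to1$, then $U(0)=0$. So $U\equiv0$, and $d\nu=dt/2\pi$. This holds for every such subsequence, so Theorem 2(b) and (5.2) give the asserted limit.

Conversely, suppose that the limit holds at a good point $x$. Then $\nu'(x)=1/2\pi$. Put $u(z)=U(e^{iz})$. Since $k_n(e^{iz},e^{iz})\le K_n(z,z)$ in $\mathbb C_+$, the bounds (5.3) and (4.4) give $0\le u(x+iy)\le Cy$. Moreover,
$$\partial_yu(x+iy)=\int_{\mathbb R}\frac{y\,d\nu(t)}{(t-x)^2+y^2}-\frac12\longrightarrow0.$$
As before $u\equiv0$, so $\gamma=1$. ∎

### Proof of Corollary 4

(a) Theorem 2(a) bounds one solution. For a second, independent solution, apply it to the Jacobi matrix with the first row and column removed, or to another boundary condition at $0$. These operations preserve the limit point property. They change $m$ by a Möbius transformation that is real for real $z$, so they preserve $\Sigma$ up to a null set.

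(b) By the Freud–Levin theorem, (A4) implies $\kappa_n(x^{(n)}_{j+1}-x^{(n)}_j)\to1$; see [ELS, §1]. By Theorem 2(b) and (5.2), $\kappa_n/n\to\nu'(x)>0$.

(c) Given Theorem 2(a), this follows from the classical argument of Freud [Fr], which we recall. For a.e. $x\in\Sigma$,
$$\int_{|t-x|\le r}|g(t)-g(x)|^2d\mu(t)=o(r).$$
Consequently $g_n(t)=\frac{g(t)-g(x)}{t-x}\mathbf 1_{\{|t-x|>1/n\}}$ satisfies $\|g_n\|^2_{L^2(\mu)}=o(n)$.

For $k\le n$, split
$$S_kg(x)-g(x)=\int(g(t)-g(x))K_k(t,x)\,d\mu(t)$$
at $|t-x|=1/n$. By Cauchy–Schwarz, the inner part is at most $K_n(x,x)^{1/2}\,o(n^{-1/2})=o(1)$, uniformly in $k$. By (A1), the outer part equals $a_k\big(d_kp_{k-1}(x)-d_{k-1}p_k(x)\big)$, where $d_k=\int g_np_k\,d\mu$. The $a_k$ are bounded, so by Bessel's inequality the absolute values of the outer parts sum to at most
$$C\,K_{n+1}(x,x)^{1/2}\|g_n\|_{L^2(\mu)}=o(n).\qquad∎$$

## 6. Proof of Theorem 5

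We recall some facts from [GP, §2 and Lemma 6.1]. Let $x\in(-1,1)$ lie outside the countable set of nodes of all Gauss and Lobatto quadratures of $\mu$. For each $n$, both $M_n^\pm(x)$ are attained by one quadrature of degree $2n-1$. It has $n$ interior nodes, including $x$, and one endpoint node $s\in\{-1,1\}$. Its mass at $x$ is $\ell=M_n^+(x)-M_n^-(x)$. Furthermore,
$$(M_n^+)'(x)=-\ell\,p'(x), \tag{6.1}$$
where $p$ is the polynomial of degree at most $2n-1$ that equals $1$ at the nodes $\le x$, equals $0$ at the nodes $>x$, and has zero derivative at the interior nodes other than $x$.

These facts are stated in [GP] for absolutely continuous measures, but they depend only on the moments up to order $2n-1$. Since $\mu$ has infinite support, its moment vector is interior to the moment cone. The moment vectors of absolutely continuous measures form a dense convex subset of that cone, so they include its interior. Hence the facts apply to $\mu$.

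**An exact formula.** Let $R$ be the polynomial of degree $n-1$ that equals $1$ at $x$ and vanishes at the other interior nodes. Put
$$q(t)=\frac{1-st}{1-sx}\,R(t)^2.$$
Take $\rho>0$ such that $(x,x+\ell\rho]$ contains no node, and consider the line $\operatorname{Re}z=x+\ell\rho$. The two functions
$$\frac{1-p(z)}{(z-x)^2q(z)},\qquad\frac{p(z)}{(z-x)^2q(z)}$$
are $O(|z|^{-2})$ at infinity. To the left of the line, the first has no pole except possibly at $x$, where its residue is $-p'(x)$. To the right of the line, the second has no pole. Adding their integrals along the line and using (6.1), we get
$$(M_n^+)'(x)=\frac1{2\pi}\int_{\mathbb R}\frac{dy}{(\rho+iy)^2\,q\big(x+\ell(\rho+iy)\big)}. \tag{6.2}$$
All zeros of $q$ are real, so
$$|q(x+\ell(\rho+iy))|\ge|q(x+\ell\rho)|. \tag{6.3}$$

**The scaling limit.** Let $K_n^s$ be the kernel of the measure $(1-st)\,d\mu(t)$. For $\deg P<n$, the quadrature gives
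$$\int P(t)R(t)(1-st)\,d\mu(t)=\ell(1-sx)P(x).$$
Hence
$$R(t)=\frac{K^s_n(t,x)}{K^s_n(x,x)},\qquad\frac1\ell=(1-sx)K_n^s(x,x). \tag{6.4}$$
The sign $s$ may depend on $n$, but only two measures occur. For a.e. $x$ we therefore have $\ell\to0$ and
$$q(x+\ell\zeta)\longrightarrow\left(\frac{\sin\pi w(x)\zeta}{\pi w(x)\zeta}\right)^2\quad\text{locally uniformly}, \tag{6.5}$$
where the right side is read as $1$ if $w(x)=0$.

Indeed, for $w(x)>0$ this is (A4). At a.e. $x$ with $w(x)=0$, the Stieltjes transform of each of the two measures has a finite real normal limit. At such a point, the upper left entry of the matrix limit in [ELS, Theorem 1.5] gives
$$K_n^s\big(x+\zeta/K_n^s(x,x),\,x\big)\big/K_n^s(x,x)\to1$$
locally uniformly.

**The derivative.** If $w(x)>0$, take $\rho=1/(2w(x))$. By (6.5) this choice is admissible for large $n$. By (6.3), dominated convergence applies in (6.2), and
$$(M_n^+)'(x)\longrightarrow\frac1{2\pi}\int_{\mathbb R}\frac{\pi^2w(x)^2}{\cosh^2(\pi w(x)y)}\,dy=w(x).$$
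If $w(x)=0$, take $\rho=1$. The limit is then $\frac1{2\pi}\int_{\mathbb R}(1+iy)^{-2}dy=0$. Reflecting $\mu$ gives the result for $M_n^-$.

**The gap.** By (6.4), the interior nodes are the zeros of $(t-x)K_n^s(t,x)$. So they interlace or coincide with the zeros of the $n$-th orthogonal polynomial of $(1-st)\,d\mu$. Each gap between consecutive Lobatto nodes contains exactly one interior node and exactly one zero of $p_n$ [GP, §2]. Thus the zero counts for $\mu$ and for $(1-st)\,d\mu$ differ by $O(1)$ on every interval.

By (6.4), the quantity $\kappa_n$ for the second measure equals $w(x)/\ell$; it is unchanged when that measure is normalized. Apply (5.1) to both measures on a common interval and let $\varepsilon\to0$. This gives
$$\frac\ell{\lambda_n(x)}=\frac{w(x)K_n(x,x)}{w(x)/\ell}\longrightarrow1$$
for a.e. $x\in\Sigma$. ∎
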